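\documentclass[11pt,leqno]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,times}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\aone}{{\mathbb A}^1}
\newcommand{\Hy}{{\mathbf H}}
\newcommand{\et}{\text{\'et}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmintro}{Theorem}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{remintro}[thmintro]{Remark}
\numberwithin{equation}{section}

\title{\bf Rank $2$ vector bundles on smooth affine threefolds\\ by classical methods}
\author{Claude}
\date{Autonomous unpublished manuscript}

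\begin{document}
\maketitle

\begin{abstract}
We give a short proof, without $\aone$-homotopy theory or higher Grothendieck--Witt groups, of the theorem of Asok and Fasel that Chern classes classify rank $2$ vector bundles on a smooth affine threefold over an algebraically closed field. There are two steps. First, stably isometric symplectic bundles of rank $2$ are isomorphic. Second, a rank $2$ bundle with $c_2=0$ is stably hyperbolic; the isometry is written down from one symmetric matrix on a surface. The argument also applies in characteristic $2$.
\end{abstract}

\begin{footnotesize}
\tableofcontents
\end{footnotesize}

\section{Introduction}
A vector bundle of rank $2$ carries an alternating form with values in its determinant. In this paper we use that form to classify rank $2$ bundles on smooth affine threefolds within the classical theory of projective modules. Let $\mathcal V_2(X)$ denote the set of such bundles on $X$, up to isomorphism.

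\begin{thmintro}[See Theorem \ref{thm:classification}]
\label{thmintro:main}
For every smooth affine threefold $X$ over an algebraically closed field $k$, the map
\[
(c_1,c_2)\colon \mathcal V_2(X)\longrightarrow \Pic(X)\times CH^2(X)
\]
is a bijection of pointed sets.
\end{thmintro}

When $\operatorname{char}k\neq2$, this is the main theorem of Asok and Fasel \cite{AF}. Surjectivity, and the classification in rank $3$, go back to Mohan Kumar and Murthy \cite{KM}. Stably free bundles were treated by Fasel \cite{Fasel} (see also \cite{FRS}), using higher Grothendieck--Witt groups. The proof in \cite{AF} combines Morel's classification of vector bundles \cite{Morel}, a twisted Postnikov tower, a description of the second $\aone$-homotopy sheaf of $SL_2$, and vanishing theorems that use Grothendieck--Witt sheaves and the Milnor conjectures.

\begin{remintro}
We know of no earlier proof in characteristic $2$; the recent account in \cite{FY} retains the restriction. Here the characteristic matters only in the proof of Lemma \ref{lem:symbols}, and a reader who wants just the theorem of \cite{AF} may skip the second half of that proof.
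\end{remintro}

Our approach is to move the problem onto a surface. After a formal reduction, we need only show that a rank $2$ bundle with $c_2=0$ splits. Such a bundle is obtained by modifying the trivial bundle along a smooth surface, using a unimodular pair $(a,b)$ of functions on that surface. The following result makes the modification stably trivial.

\begin{thmintro}[See Theorem \ref{thm:matrix}]
\label{thmintro:matrix}
Suppose $\Spec A$ is a smooth affine surface over $k$, $(a,b)\in A^2$ is unimodular, and $b$ cuts out a smooth curve. For some $n\geq1$, there is a symmetric $n\times n$ matrix $T$ over $A$ such that
\[
\diag(a,0,\ldots,0)+T\diag(b,1,\ldots,1)\in GL_n(A).
\]
\end{thmintro}

The point is that a symmetric matrix always lifts from the surface to the threefold, where it defines a symplectic transformation. A cancellation theorem for symplectic modules (Theorem \ref{thm:cancellation}) then removes the stabilization. Beyond textbook material, we quote Suslin's cancellation and factorial theorems, Lindel's theorem, the affine Roitman theorem, and Merkurjev's theorem on symbols of degree $2$ (Kato's in characteristic $2$).

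\begin{remintro}
Several of the ideas have a history. The symplectic approach to rank $2$ modules comes from Bass \cite{BassLib} and Vaserstein \cite{SV}. Section \ref{section:cancellation} follows the plan Syed used for free modules \cite{SyedOrbits}, \cite[Theorem 3.1]{SyedReal}: complete a vector to a matrix whose class in $K_1$ is symplectic, and apply the stability argument of Rao and van der Kallen \cite{RvdK}. Lemmas \ref{lem:squares} and \ref{lem:path} replace his use of the Witt group of a quadric, and they allow arbitrary determinants. In characteristic unequal to $2$, Lemma \ref{lem:symbols} is a familiar fact about Brauer groups of surfaces (compare \cite{AM}). The patching of lattices in Section \ref{section:surfaces} is the purity argument of Colliot-Th\'el\`ene and Sansuc \cite{CTS}. Joining Lagrangians by symmetric shears is the theme of \cite{BL}.
\end{remintro}

Section \ref{section:preliminaries} contains preliminaries. Sections \ref{section:cancellation} and \ref{section:surfaces} are independent of each other, and are combined in Section \ref{section:classification}.

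\section{Projective and symplectic modules}
\label{section:preliminaries}
This section states the results on projective modules that we quote, and fixes notation for alternating forms. Throughout, $k$ is algebraically closed, varieties are irreducible, and projective modules are finitely generated. (A disconnected smooth scheme is treated one component at a time.) An element of a projective module is \emph{unimodular} if it vanishes nowhere.

\subsubsection*{Classical results}
\begin{thm}
\label{thm:classical}
The following statements hold.
\begin{itemize}
\item[i)] \textup{(Suslin \cite[Theorem 1]{SuslinCanc})} Over a finitely generated $k$-algebra of dimension $d$, stably isomorphic projective modules of rank $\geq d$ are isomorphic.
\item[ii)] \textup{(Suslin \cite[Theorem 2]{SuslinFact})} If $(a_0,a_1,a_2,a_3)$ is unimodular over a commutative ring, then $(a_0^6,a_1,a_2,a_3)$ is the first column of an invertible matrix.
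\item[iii)] \textup{(Lindel \cite{Lindel})} If $R$ is a smooth $k$-algebra, every projective $R[t]$-module is extended from $R$.
\item[iv)] \textup{(Bass--Heller--Swan \cite[Chapter XII]{Bass})} If $R$ is a smooth $k$-algebra, then
\[
K_1(R[\lambda_1^{\pm1},\ldots,\lambda_r^{\pm1}])=K_1(R)\oplus\textstyle\bigoplus_i\,[\lambda_i]\cdot K_0(R).
\]
\item[v)] \textup{(Affine Roitman theorem \cite{Srinivas}; see also \cite{Krishna})} If $X$ is a smooth affine threefold over $k$, then $CH^3(X)$ is torsion free.
\end{itemize}
\end{thm}

\begin{lem}
\label{lem:chern}
Let $Y$ be a smooth affine variety of dimension $d=2$ or $3$.
\begin{itemize}
\item[i)] An element of $K_0(Y)$ is determined by its rank and Chern classes.
\item[ii)] Every element of $\Pic(Y)\times CH^2(Y)$ is $(c_1,c_2)$ of a vector bundle of some rank.
\item[iii)] The group $CH^d(Y)$ is divisible.
\end{itemize}
\end{lem}

\begin{proof}
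Let $F^i$ be the filtration of $K_0(Y)$ by codimension of support. The map $CH^i(Y)\to F^i/F^{i+1}$ is onto, and its composite with $c_i$ is multiplication by $(-1)^{i-1}(i-1)!$ \cite[Example 15.3.6]{Fulton}. So $c_i\colon F^i/F^{i+1}\to CH^i(Y)$ is bijective for $i=1,2$, and is injective for $i=3$ by Theorem \ref{thm:classical}(v). This gives (i) and (ii). For (iii), every closed point lies on a curve in $Y$, whose normalization is affine and therefore has divisible Picard group.
\end{proof}

\subsubsection*{General position}
Let $Y=\Spec A$ be a smooth variety, $J\subset A$ an ideal, $U=Y\setminus V(J)$, and $p$ an element of a projective module $E$. Multiply a finite generating set of $JE$ by $1$ and by generators of the $k$-algebra $A$, and let $\Gamma$ be the $k$-span of these products. By a \emph{general} element of $p+JE$ we mean one in a suitable dense open subset of $p+\Gamma$. Zero loci are allowed to be empty.

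\begin{lem}
\label{lem:general}
Let $p'\in p+JE$ be general.
\begin{itemize}
\item[i)] For a given closed $Z\subset Y$, the zero set of $p'$ in $Z\cap U$ has dimension at most $\dim Z-\operatorname{rank}E$.
\item[ii)] If $E$ has rank $1$, the zero scheme of $p'$ in $U$ is smooth of codimension $1$.
\item[iii)] If $\dim Y=3$ and $E$ has rank $r$, then for general $\phi\in\Hom(E,A^r)$ the equation $\det\phi=0$ defines a smooth surface, and $\operatorname{coker}\phi$ is a line bundle on it.
\end{itemize}
\end{lem}

\begin{proof}
For each closed point $y\in U$, the map from $\Gamma$ to the space of $1$-jets $E/\mathfrak m_y^2E$ is onto. Counting dimensions in $(Z\cap U)\times\Gamma$, a condition of codimension $c$ on $1$-jets holds for general $p'$ on a subset of $Z\cap U$ of dimension at most $\dim Z-c$. This proves (i). It also proves (ii), since the vanishing of a $1$-jet has codimension $\dim Y+1$. In (iii), the $1$-jet of $\det\phi$ vanishes if $\phi(y)$ has corank $\geq2$, or if it has corank $1$ and three independent linear conditions on the derivative hold. Both conditions have codimension $4$, so neither occurs.
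\end{proof}

\subsubsection*{Symplectic modules}
Fix an invertible $A$-module $L$. A \emph{symplectic module} is a projective module $V$ with an alternating form $\chi\colon V\times V\to L$ inducing an isomorphism $V\cong\Hom(V,L)$. Any projective module of rank $2$ with determinant $L$ is an example. So is
\[
\Hy(E)=E\oplus\Hom(E,L),\qquad \chi((x,\xi),(y,\eta))=\eta(x)-\xi(y),
\]
for any projective module $E$. Put $\Hy=\Hy(A)=A\oplus L$. A \emph{Lagrangian} is a direct summand $\Lambda$ with $\Lambda=\Lambda^\perp$. For unimodular $v\in V$, put $V(v)=v^\perp/Av$.

\begin{lem}
\label{lem:symplectic}
Let $V\neq0$ be a symplectic module on a smooth affine variety of dimension $\leq3$.
\begin{itemize}
\item[i)] If $v\in V$ is unimodular, then $V\cong V(v)\perp\Hy$.
\item[ii)] There is an isometry $V\cong P\perp\Hy^m$ with $P$ of rank $2$.
\item[iii)] There is a symplectic module $V'$ with $V\perp V'\cong\Hy^n$ for some $n$.
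\end{itemize}
\end{lem}

\begin{proof}
The surjection $\chi(v,\cdot)\colon V\to L$ has a section $j$, and $Av\oplus j(L)\cong\Hy$ has orthogonal complement $V(v)$. This is (i). A module of rank $\geq4$ has a unimodular element by Lemma \ref{lem:general}(i), whence (ii).

For (iii), the diagonal $\Lambda$ is a Lagrangian of $(V,\chi)\perp(V,-\chi)$. On a complement $N$ of $\Lambda$, write the form as $\beta(x,y)-\beta(y,x)$ with $\beta$ bilinear; this is possible because $N$ is projective. Define $f\colon N\to\Lambda$ by requiring that $f(x)$ pair with $y\in N$ to give $-\beta(x,y)$. The graph of $f$ is an isotropic complement of $\Lambda$, so $(V,\chi)\perp(V,-\chi)\cong\Hy(V)$. Now add $\Hy(Q)$, where $V\oplus Q$ is free.
\end{proof}

\section{Cancellation of hyperbolic planes}
\label{section:cancellation}
In this section, $X=\Spec R$ is a smooth affine threefold and forms take values in a fixed invertible module $L$. Our aim is Theorem \ref{thm:cancellation}. General position cancels all but the last copy of $\Hy$. For the last copy, we deform unimodular elements in a module of rank $4$.

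\subsubsection*{The stable range}
\begin{lem}
\label{lem:stable}
Let $V$ be a symplectic module of rank $\geq4$.
\begin{itemize}
\item[i)] If $V'\perp\Hy$ and $V\perp\Hy$ are isometric, so are $V'$ and $V$.
\item[ii)] Every isometry of $V\perp\Hy$ has the same class in $K_1(R)$ as some isometry of $V$.
\end{itemize}
\end{lem}

\begin{proof}
Write $V\perp\Hy=R\oplus V\oplus L$. The formulas
\[
\begin{aligned}
\rho_{w,m}(a,p,l)&=(a,\ p+aw,\ l+am-\chi(w,p)), && w\in V,\ m\in L,\\
\tau_w(a,p,l)&=(a+\chi(w,p),\ p+lw,\ l), && w\in V\otimes L^{-1},
\end{aligned}
\]
define isometries. They are unitriangular, hence trivial in $K_1(R)$.

A product of these maps carries any unimodular $(a,p,l)$ to $e=(1,0,0)$. Indeed, by Lemma \ref{lem:general}(i), after applying some $\rho_{w,0}$ the zeros of $p$ lie in $\{a=0\}$, hence in $\{l\neq0\}$. By the same lemma, after applying some $\tau_w$ the element $p$ has no zeros. Another $\tau_w$ then makes $a=1$, and $\rho_{-p,-l}$ produces $e$.

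Statement (i) follows because $e^\perp/Re=V$. In (ii), we may now suppose that the isometry fixes $e$. It then preserves the flag $Re\subset e^\perp\subset V\perp\Hy$ and is the identity on the first and last quotients. Its class is therefore that of the induced isometry of $V$.
\end{proof}

\subsubsection*{Homotopies in rank $4$}
Let $V$ be a symplectic module of rank $4$ with a unimodular element $e$, and write $V=Re\oplus E$ as a module. Let $\simeq$ be the equivalence relation on unimodular elements of $V$ generated by $v(0)\simeq v(1)$ for unimodular $v(t)\in V[t]$. It is preserved by $GL(V)$. Lindel's theorem, applied to $v(t)^\perp/R[t]v(t)$, shows that
\begin{equation}
\label{eqn:lindel}
v\simeq v'\quad\Longrightarrow\quad V(v)\cong V(v')\ \text{ as $R$-modules}.
\end{equation}
The next lemma is a version for projective modules of an argument from \cite{RvdK}.

\begin{lem}
\label{lem:k1}
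If $g,g'\in GL(V)$ have the same class in $K_1(R)$, then $ge\simeq g'e$.
\end{lem}

\begin{proof}
We may suppose $g'=1$. The ring $R'=\{f\in R[t]:f(0)=f(1)\}=R[t^2-t,t^3-t^2]$ is a finitely generated $k$-algebra of dimension $4$. By Milnor patching \cite[\S2]{Milnor},
\[
M(g)=\{v\in V[t]:v(1)=gv(0)\}
\]
is a projective $R'$-module with $M(g)\otimes_{R'}R[t]=V[t]$. Thus $M(1)\cong M(g)$ if and only if $g=\phi(1)\phi(0)^{-1}$ for some $\phi\in GL(V[t])$. This criterion is valid in any rank.

Since $[g]=0$, some stabilization $g\oplus1_Q$ is a product of elementary matrices, and so satisfies the criterion. Hence $M(g)$ and $M(1)$ are stably isomorphic. They have rank $4$, so they are isomorphic by Theorem \ref{thm:classical}(i). The resulting path $\phi(t)\phi(0)^{-1}e$ joins $e$ to $ge$.
\end{proof}

Fix $0\neq s\in R$ such that $L[1/s]$ and $E[1/s]$ are free. After replacing $s$ by a power, there is a free submodule $E_0\cong R^3$ with $sE\subset E_0\subset E$.

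\begin{lem}
\label{lem:squares}
For every unimodular $v\in V$, there is $g\in GL(V)$ with $g\equiv1\pmod s$ and $v\simeq g^2e$.
\end{lem}

\begin{proof}
Write $v=(x,q)\in R\oplus E$. Since $(x,q)\simeq(x,q+xw)$ for any $w\in E$, Lemma \ref{lem:general}(i) lets us assume that the zero set $Z$ of $q$ is finite and disjoint from $\{s=0\}$. For $z\in Z$, choose $\delta_z\in s^3R$ with value $1$ at $z$ and $0$ at the other points of $Z$. Introduce variables $\lambda=(\lambda_z)_{z\in Z}$, and put
\[
B=R[\lambda_z^{\pm1}:z\in Z],\qquad a=1+\sum_{z\in Z}(\lambda_z-1)\delta_z.
\]
The element $u=(a,(1-a)q)$ lies in $(R\oplus E_0)\otimes_R B=B^4$ and is congruent to $e$ modulo $s^2B^4$. It is unimodular in $B^4$: a zero of $a$ lies neither over $\{s=0\}$ nor over $Z$. It is even unimodular over the subring $B'=k+s^2B$, because $\sum c_iu_i=1$ gives $a+\sum(1-a)c_iu_i=1$.

By Theorem \ref{thm:classical}(ii), there is $h(\lambda)\in GL_4(B')$ with
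\[
h(\lambda)e=(a^6,(1-a)q).
\]
This matrix is constant modulo $s^2$, and $h(1)e=e$. Replacing it by $h(\lambda)h(1)^{-1}$, we may assume $h(1)=1$ and $h\equiv1\pmod{s^2}$. As $sV\subset R\oplus E_0\subset V$, it follows that $h$ and $h^{-1}$ extend to automorphisms of $V\otimes_RB$ that are the identity modulo $s$.

By Theorem \ref{thm:classical}(iv), the class of the automorphism $h$ of $V\otimes_RB$ is $\sum_z[\lambda_z]\cdot\kappa_z$ with $\kappa_z\in K_0(R)$. Consequently $[h(\mu^2)]=2[h(\mu)]$ in $K_1(R)$ for every $\mu\in(k^\times)^Z$. Choose $\mu$ with $\mu_z^{12}=x(z)$, put $g=h(\mu)$, and specialize $a$ at $\lambda=\mu^2$. Then $a^6$ and $x$ have the same values on $Z$, and
\[
v\simeq(a^6,q)\simeq(a^6,(1-a)q)=h(\mu^2)e\simeq g^2e.
\]
The first two homotopies are straight lines, and the last comes from Lemma \ref{lem:k1}.
\end{proof}

For $g\in GL(V)$, define $\check g\in GL(V)$ by $\chi(gx,\check gy)=\chi(x,y)$.

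\begin{lem}
\label{lem:path}
If $g\equiv1\pmod s$, then $ge\simeq\check ge$.
\end{lem}

\begin{proof}
Choose $f\in sV$ such that $\chi(e,f)$ generates $L[1/s]$, and set
\[
u(t)=(1-t)\,ge+t\,\check ge+t(1-t)\,\check gf.
\]
Where $s=0$, this element equals $e$. Where $t=0$ or $1$, it equals $ge$ or $\check ge$. Everywhere else it is nonzero because $\chi(ge,u(t))=t(1-t)\chi(e,f)$. So $u(t)$ is unimodular.
\end{proof}

\subsubsection*{The cancellation theorem}
\begin{thm}
\label{thm:cancellation}
If $P$ and $P'$ are symplectic $R$-modules of rank $2$, and $P\perp\Hy^n$ is isometric to $P'\perp\Hy^n$ for some $n$, then $P$ and $P'$ are isomorphic as $R$-modules.
\end{thm}

\begin{proof}
By Lemma \ref{lem:stable}(i), we may take $n=1$. Put $V=P\perp\Hy$. Then $P\cong V(e)$ and $P'\cong V(v)$ for unimodular $e,v\in V$. Lemmas \ref{lem:squares} and \ref{lem:path} give $g\in GL(V)$ with $v\simeq g^2e\simeq g\check ge$.

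The form $\chi$ identifies $\Hy(V)$ with $V\oplus V$, and then $g\oplus\check g$ is an isometry of $\Hy(V)$. Extend it by the identity to $V\perp\Hy(V\oplus Q)$, where $V\oplus Q$ is free. Repeated use of Lemma \ref{lem:stable}(ii) yields an isometry $\gamma$ of $V$ with $[\gamma]=[g\check g]$ in $K_1(R)$. By Lemma \ref{lem:k1}, $v\simeq\gamma e$. Hence $V(v)\cong V(\gamma e)\cong V(e)$ by \eqref{eqn:lindel}.
\end{proof}

\section{Symmetric matrices on affine surfaces}
\label{section:surfaces}
The purpose of this section is to prove Theorem \ref{thmintro:matrix}. Let $S=\Spec A$ be a smooth affine surface with function field $K$. Let $(a,b)\in A^2$ be unimodular, and suppose $C=\Spec A/bA$ is a smooth curve, not necessarily connected. If $b$ is a unit, the $1\times1$ matrix $T=(1-a)/b$ works, so we assume $C\neq\emptyset$; in particular $a\neq0$. We will construct a symmetric form with polar part $\langle a/b\rangle$ along $C$ that is otherwise regular and nondegenerate.

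\subsubsection*{Symbols with prescribed residues}
For a prime divisor $D\subset S$, write $A_D$, $v_D$ and $k(D)$ for its local ring, valuation and function field. For $f,g\in K^\times$, let $\partial_D(f,g)$ be the class of $f^{v_D(g)}/g^{v_D(f)}$ in $k(D)^\times/k(D)^{\times2}$. This is the tame symbol modulo squares; signs play no role since $-1$ is a square.

\begin{lem}
\label{lem:symbols}
There are finitely many $f_i,g_i\in K^\times$ such that $\prod_i\partial_D(f_i,g_i)$ is the class of $a$ for each component $D$ of $C$, and is trivial for every other prime divisor $D$ of $S$.
\end{lem}

\begin{proof}
Suppose $\operatorname{char}k\neq2$. In the Gysin sequence
\[
H^2_{\et}(S\setminus C,\Z/2)\longrightarrow H^1_{\et}(C,\Z/2)\longrightarrow H^3_{\et}(S,\Z/2),
\]
the last group vanishes because $S$ is an affine surface \cite[VI.5.4 and VI.7.2]{Milne}. Lift the Kummer class of the unit $a|_C$ to the first group. Its image in $H^2(K,\Z/2)$ has residue $(a)$ along $C$ and no other residue on $S$. By Merkurjev's theorem \cite{Merkurjev}, every element of $H^2(K,\Z/2)$ is a sum of symbols $(f_i)\cup(g_i)$. The residue of such a symbol at $D$ is $\partial_D(f_i,g_i)$, and the lemma follows.

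Suppose $\operatorname{char}k=2$, and let $\mathcal C$ be the Cartier operator on $\Omega^2_K$. It commutes with residues and does not increase pole orders. Bounding poles on a normal compactification of $S$, we see that $\Omega^2_A$ is a union of finite-dimensional $\mathcal C$-stable subspaces. Each is the sum of a part on which the semilinear map $\mathcal C$ is nilpotent and a part with a basis of fixed vectors. As $k$ is algebraically closed, $\mathcal C-1$ is therefore surjective on $\Omega^2_A$.

Choose $\omega\in b^{-1}\Omega^2_A$ with residue $\dlog a$ on $C$. Then $(\mathcal C-1)\omega$ has zero residue, so it is regular. After subtracting a regular form from $\omega$, we may thus assume $\mathcal C\omega=\omega$. By Kato's theorem \cite[Theorem 2.1]{BK}, every form fixed by $\mathcal C$ is a sum $\sum\dlog f_i\wedge\dlog g_i$. Its residue at $D$ is $\dlog\prod_i\partial_D(f_i,g_i)$. The lemma follows because the kernel of $\dlog$ on $k(D)^\times$ consists of the squares.
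\end{proof}

\subsubsection*{Unimodular lattices}
Let $\varphi=\langle\alpha_1,\ldots,\alpha_r\rangle$ be a diagonal symmetric bilinear form with $\alpha_i\in K^\times$, and let $\pi$ be a uniformizer at $D$. Suppose that an even number of the $\alpha_i$ have odd valuation. Write $d_D(\varphi)$ for the class in $k(D)^\times/k(D)^{\times2}$ of the product of the $\alpha_i\pi^{-v_D(\alpha_i)}$ over these indices. This invariant is multiplicative on orthogonal sums, and checking the parities of $v_D(f)$ and $v_D(g)$ gives
\begin{equation}
\label{eqn:pfister}
d_D\langle1,f,g,fg\rangle=\partial_D(f,g).
\end{equation}
A lattice is \emph{unimodular} if the form restricts to an integral perfect pairing on it.

\begin{lem}
\label{lem:lattice}
If $d_D(\varphi)$ is defined and trivial, then $\varphi$ has a unimodular $A_D$-lattice.
\end{lem}

\begin{proof}
After rescaling the basis, $\varphi=\varphi_0\perp\pi\varphi_1$, where $\varphi_0$ and $\varphi_1$ are unimodular on lattices $M_0$ and $M_1$. The reduction of $\varphi_1$ has even rank and square determinant. Every nonzero form over $k(D)$ with these properties has an isotropic vector $x$: this is immediate in rank $2$, and is Tsen's theorem in higher rank. Passing to $x^\perp/k(D)x$ and using induction, we find a totally isotropic subspace of half dimension in $M_1/\pi M_1$. Let $M_1'\subset M_1$ be its preimage. On $M_0\oplus\pi^{-1}M_1'$, the form $\varphi$ is integral and has unit determinant.
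\end{proof}

\subsubsection*{Construction of the matrix}
\begin{thm}
\label{thm:matrix}
There is a symmetric matrix $T$ over $A$ such that $\diag(a,0,\ldots,0)+T\diag(b,1,\ldots,1)$ is invertible.
\end{thm}

\begin{proof}
With $f_i,g_i$ as in Lemma \ref{lem:symbols}, put
\[
\psi=\langle ab,b\rangle\perp\mathop{\perp}_i\langle1,f_i,g_i,f_ig_i\rangle,\qquad\varphi=\langle a/b\rangle\perp\psi.
\]
By \eqref{eqn:pfister}, we have $d_D(\psi)=1$ for $D\subset C$ and $d_D(\varphi)=1$ for $D\not\subset C$, so Lemma \ref{lem:lattice} applies. For $D\subset C$, let $M_D$ be the sum of $A_De_1$ and a unimodular lattice for $\psi$, where $e_1$ is the first basis vector. For $D\not\subset C$, let $M_D$ be a unimodular lattice for $\varphi$, chosen to be the standard lattice whenever all diagonal entries are units at $D$. Then $M=\bigcap_DM_D$ is a finitely generated reflexive $A$-module with localizations $M_D$ \cite[VII, \S4.3]{Bourbaki}. It is projective because $A$ is regular of dimension $2$.

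The form $b\varphi$ is $A$-valued on $M$. The first coordinate $x_1(m)$ of an element $m\in M$ restricts to a rational function on $C$, and on $C$ we have
\[
b\varphi(m,m')=a\,x_1(m)x_1(m').
\]
Since $a|_C$ is a unit and $C$ is normal, taking $m'=m$ shows that $x_1(m)|_C$ is regular. Lift the resulting map $M\to A/bA$ to a linear form $\xi\colon M\to A$. Then
\begin{equation}
\label{eqn:polar}
\varphi=T_0+\frac ab\,\xi\otimes\xi,\qquad\text{and}\qquad b\det\varphi\ \text{ generates }\ (\det M)^{\otimes-2},
\end{equation}
where $T_0$ is an $A$-valued symmetric form on $M$. The second assertion holds because it holds at every $D$.

Both assertions in \eqref{eqn:polar} persist if we add to $M$ a projective module with a unimodular symmetric form, extending $\xi$ by zero. We use this to make $M$ free. First add $\det M$ with the form $b\det\varphi$, which makes $c_1(M)=0$. By Lemma \ref{lem:chern}(ii) and (iii), there is then a projective module $N$ with $c_1(N)=0$ and $2c_2(N)=-c_2(M)$. Adding $N\oplus N^*$ with its hyperbolic symmetric form makes $M$ stably free, by Lemma \ref{lem:chern}(i). Adding copies of $\langle1\rangle$ makes it free.

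Now view $T_0$ as a matrix and $\xi$ as a column, and set
\[
T=\begin{pmatrix}0&1&0\\1&0&\xi^t\\0&\xi&T_0\end{pmatrix}.
\]
The upper left $2\times2$ block of $T+\diag(a/b,0,\ldots,0)$ has determinant $-1$ and Schur complement $T_0+\frac ab\xi\xi^t$. The matrix in the statement therefore has determinant $-b\det\varphi$, which is a unit.
\end{proof}

\begin{rem}
\label{rem:components}
We may enlarge $T$ by an identity block, so the theorem also holds for disconnected $S$.
\end{rem}

\section{Lagrangians and the classification of rank $2$ bundles}
\label{section:classification}
We now return to a smooth affine threefold $X=\Spec R$ and prove Theorem \ref{thmintro:main}. Both injectivity and surjectivity use the following form of the classical elementary transformation of a vector bundle along a divisor.

\subsubsection*{Modification along a surface}
Let $I\subset R$ be an invertible ideal, and put $A=R/I$. Give $W=R^n\oplus R^n$ the standard form $x\cdot y'-x'\cdot y$. For a Lagrangian $\Lambda\subset W/IW$, let $W_\Lambda\subset W$ be its preimage. Locally, $W_\Lambda$ has a basis obtained from a basis of $W$ by multiplying $n$ of the vectors by a generator of $I$. The form on $W_\Lambda$ takes values in $I$, and its determinant in such a basis generates $I^{2n}$. So $W_\Lambda$ is a symplectic module with values in $L=I$. If $\Lambda$ is $A^n\oplus0$ or $0\oplus A^n$, then $W_\Lambda\cong\Hy^n$.

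For a symmetric matrix $T$ over $A$, consider the \emph{shears}
\[
(x,y)\longmapsto(x,\ y+Tx)\qquad\text{and}\qquad(x,y)\longmapsto(x+Ty,\ y)
\]
of $W/IW$. They lift to isometries of $W$, because $T$ lifts to a symmetric matrix over $R$. Thus shearing $\Lambda$ does not change the isometry class of $W_\Lambda$.

\begin{prop}
\label{prop:splitting}
If $P$ is a projective $R$-module of rank $2$ with $c_2(P)=0$, then $P\cong R\oplus\det P$.
\end{prop}

\begin{proof}
Put $L=\det P$. By Lemma \ref{lem:chern}(i) and Theorem \ref{thm:classical}(i), $P\oplus R\cong R^2\oplus L$. So $P$ is the kernel of a surjection
\[
R^2\oplus L\longrightarrow R,\qquad(x,y,l)\longmapsto ax-by+\iota(l).
\]
Elementary automorphisms of the source allow us to change $\iota$ by any element of $(a,b)L^{-1}$. By Lemma \ref{lem:general}(ii), we may therefore assume that $\iota$ identifies $L$ with the ideal $I$ of a smooth surface $S=\Spec A$. Changing $b$ by a multiple of $a$ in the same way, we may assume that $b$ cuts out a smooth curve on $S$. The pair $(a,b)$ is unimodular over $A$, so
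\[
P\cong\{(x,y)\in R^2:ax-by\in I\}
\]
is the modification of $R^2$ along the Lagrangian $A\cdot(b,a)$. If $S$ is empty, we are done.

Otherwise, take an $n\times n$ matrix $T$ as in Theorem \ref{thm:matrix} and Remark \ref{rem:components}. Put
\[
\alpha=\diag(a,0,\ldots,0),\qquad\beta=\diag(b,1,\ldots,1),\qquad\Lambda=\{(\beta z,\alpha z):z\in A^n\}.
\]
Then $W_\Lambda=P\perp\Hy^{n-1}$. Since $\alpha+T\beta$ is invertible, the first shear by $T$ carries $\Lambda$ to the graph $\{(Qy,y):y\in A^n\}$ of $Q=\beta(\alpha+T\beta)^{-1}$. This graph is isotropic, so $Q$ is symmetric. The second shear by $-Q$ carries it to $0\oplus A^n$. Hence $P\perp\Hy^{n-1}\cong\Hy^n$, and Theorem \ref{thm:cancellation} gives $P\cong R\oplus L$.
\end{proof}

\subsubsection*{The classification}
\begin{thm}
\label{thm:classification}
If $X$ is a smooth affine threefold over an algebraically closed field, then $(c_1,c_2)\colon\mathcal V_2(X)\to\Pic(X)\times CH^2(X)$ is bijective.
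\end{thm}

\begin{proof}
\emph{Injectivity.} Suppose $P$ and $P'$ have rank $2$ and the same Chern classes. Regard both as symplectic modules with values in their common determinant $L$. By Lemma \ref{lem:symplectic}, there are symplectic modules $V$ and $P''$, the latter of rank $2$, such that
\[
P\perp V\cong\Hy^n\qquad\text{and}\qquad P'\perp V\cong P''\perp\Hy^{n-1}.
\]
The Whitney formula gives $c(P'')=c(\Hy)$, so $c_2(P'')=0$. By Proposition \ref{prop:splitting}, $P''$ has a unimodular element, and so it is isometric to $\Hy$. Therefore
\[
P\perp\Hy^n\cong P\perp P'\perp V\cong P'\perp\Hy^n,
\]
and $P\cong P'$ by Theorem \ref{thm:cancellation}.

\emph{Surjectivity.} This is due to \cite{KM}; we include a proof by the construction above. By Lemma \ref{lem:chern}(ii), the prescribed classes are $c_1$ and $c_2$ of a projective module $E$ of some rank $r$. Lemma \ref{lem:general}(iii) gives an exact sequence $0\to E\to R^r\to N\to0$, where $N$ is a line bundle on a smooth surface $\Spec A$, with $A=R/I$. If the surface is empty, then $E$ is free and $R^2$ will do.

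Otherwise, Lemma \ref{lem:chern} provides a projective $A$-module $F$, of constant rank $n\geq1$, with $c_1(F)=c_1(N)$ and $2c_2(F)=c_1(N)^2$. The $A$-valued symplectic module $F\oplus F^*$ has trivial Chern classes. Its rank $2$ summand from Lemma \ref{lem:symplectic}(ii) is free, by Lemma \ref{lem:chern}(i) and Theorem \ref{thm:classical}(i). Hence $F\oplus F^*$ is isometric to $W/IW$. Let $\Lambda\subset W/IW$ correspond to $F^*$, so that $W/W_\Lambda\cong F$, and write $W_\Lambda\cong P\perp\Hy^{n-1}$.

In $K_0(X)$ modulo classes of closed points, we have $[F]\equiv[N]+(n-1)[A]$ and $[\Hy]=2-[A]$. Thus
\[
[P]=2n-[F]-(n-1)(2-[A])\equiv2-[N]=[E]-(r-2).
\]
Classes of closed points do not affect $c_1$ or $c_2$, so $P$ has the prescribed Chern classes.
\end{proof}

Chern classes depend only on the class in $K_0(X)$, so the cancellation theorem of \cite{AF} follows as well, now in every characteristic.

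\begin{cor}
On a smooth affine threefold over an algebraically closed field, stably isomorphic vector bundles of rank $2$ are isomorphic.
\end{cor}

\end{document}
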